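# A sharper Seiberg–Witten obstruction to Einstein metrics, and non-Einstein quotients of Einstein four-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Seiberg–Witten basic class on a closed Einstein four-manifold with $b^+\ge2$ satisfies $2\chi+3\tau\ge\frac{13}{18}(c_1^+)^2$. This improves LeBrun's constant $\frac23$, and lowers the threshold in his obstruction for $k$-fold blow-ups from $k\ge\frac13c_1^2$ to $k\ge\frac5{18}c_1^2$. It extends Şuvaina's theorems on finite cyclic fundamental groups from slope $c_1^2/\chi_h<6$ to slope $<13/2$. In the new range, the universal covers of the non-Einstein manifolds themselves admit Einstein metrics.

## 1. Introduction

Manifolds are closed, connected, oriented and smooth unless stated otherwise. For a four-manifold, put $c_1^2=2\chi+3\tau$ and $\chi_h=(\chi+\tau)/4$, and call $c_1^2/\chi_h$ its *slope*. Write
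$$N(x,y)=(2x-1)\,\mathbb{CP}^2\ \#\ (10x-y-1)\,\overline{\mathbb{CP}}{}^2$$
for the standard connected sum with $(\chi_h,c_1^2)=(x,y)$. Given a metric, $a^+$ denotes the self-dual harmonic part of a real cohomology class $a$.

### Known results

LeBrun [L3] proved that a Seiberg–Witten basic class $c_1(\mathfrak s)$ on an Einstein four-manifold with $b^+\geq 2$ satisfies
$$2\chi+3\tau\ \ge\ \tfrac23\,(c_1(\mathfrak s)^+)^2 .$$
He deduced that if $X$ has a nonzero Seiberg–Witten invariant and $c_1^2(X)>0$, then $X\#k\overline{\mathbb{CP}}{}^2$ has no Einstein metric for $k\ge\frac13c_1^2(X)$. His earlier thresholds were $\frac23$ and $\frac{25}{57}$ [L1, L2]. To my knowledge, $\frac13$ has not been improved since 2001. See [L5] for a recent survey of the subject.

If $c_1^2(X)\le9\chi_h(X)$, this obstruction reaches only slopes at most $6$. No simply connected symplectic manifold with $c_1^2>9\chi_h$ is known [FHP]. Below slope $6$, there are the following results.

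* Braungardt and Kotschick [BK] found simply connected topological manifolds with arbitrarily many Einstein smooth structures and infinitely many non-Einstein ones.
* Şuvaina's main theorem [Su] gives, for every $d\ge2$, infinitely many families with fundamental group $\mathbb Z/d$ and properties (1)–(4) of Theorem 3 below.
* Şuvaina also found infinitely many free $\mathbb Z/d$-actions on $N(x,y)$ with no invariant Einstein metric, whenever $d$ divides $x$ and $y$ and $0<y<(6-\varepsilon)x-C(\varepsilon,d)$.

On the existence side, Li and Sun [LS, Theorem 1.2] recently proved that a connected sum of copies of $\mathbb{CP}^2$ and $\overline{\mathbb{CP}}{}^2$ has a $T^2$-invariant Einstein metric if and only if $\chi\ge3|\tau|$. These metrics have positive scalar curvature; see also [LL, §2]. Ozuch [O] independently constructed such metrics in the equality case. For $\tau\le0$, the Li–Sun condition says exactly that the slope is at least $6$. Thus their existence range begins where the old obstruction stops.

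### New results

**Theorem 1.** Let $(M,g)$ be an Einstein four-manifold with $b^+\ge2$, and let $\mathfrak s$ be a spin$^c$ structure with nonzero Seiberg–Witten invariant. Then
$$(2\chi+3\tau)(M)\ \ge\ \tfrac{13}{18}\,(c_1(\mathfrak s)^+)^2 .$$
The inequality is strict if $c_1(\mathfrak s)^+\ne0$.

**Corollary 2.** Let $X$ have $b^+\ge2$, $c_1^2(X)>0$ and a nonzero Seiberg–Witten invariant. Let $\Sigma$ be a rational homology four-sphere. Then $X\#\Sigma\#k\overline{\mathbb{CP}}{}^2$ has no Einstein metric if $k\ge\frac5{18}c_1^2(X)$.

For example, a smooth sextic in $\mathbb{CP}^3$ blown up seven times has no Einstein metric. LeBrun's bound requires eight blow-ups.

The next theorem strengthens Şuvaina's main theorem. The range of slopes and property (5) are new.

**Theorem 3.** Let $d\ge2$ and $6<\sigma<13/2$. There are four-manifolds $Z_i$ and $M_{i,j}$, for $i,j\in\mathbb N$, with fundamental group $\mathbb Z/d$, such that $\chi(Z_i)\to\infty$, the slopes of the $Z_i$ tend to $\sigma$, and:

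1. For fixed $i$, the manifolds $Z_i,M_{i,1},M_{i,2},\dots$ are homeomorphic and pairwise non-diffeomorphic.
2. $Z_i$ has a Kähler–Einstein metric, and no $M_{i,j}$ has an Einstein metric.
3. The universal cover $\widetilde M_{i,j}$ is diffeomorphic to $b^+(\widetilde Z_i)\,\mathbb{CP}^2\#\,b^-(\widetilde Z_i)\,\overline{\mathbb{CP}}{}^2$.
4. $\widetilde Z_i$ and $\widetilde M_{i,j}$ are not diffeomorphic, but become so after connected sum with one $\mathbb{CP}^2$.
5. $\widetilde M_{i,j}$ has an Einstein metric of positive scalar curvature.

**Theorem 4.** For each $\varepsilon\in(0,1)$ there is a constant $C$ with the following property. Let $\Gamma$ be a group of order $d\ge2$ acting freely on $S^3$, for example $\mathbb Z/d$. Let $x,y$ be positive multiples of $d$ with
$$y\le\left(\tfrac{13}2-\varepsilon\right)x-dC .$$
Then $N(x,y)$ has infinitely many smoothly inequivalent free $\Gamma$-actions, none of which preserves an Einstein metric. If also $y\ge6x$, then $N(x,y)$ itself has an Einstein metric.

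**Corollary 5.** For every $n$, there are infinitely many simply connected topological four-manifolds, each having a smooth structure with a positive Einstein metric, at least $n$ smooth structures with negative Einstein metrics, and infinitely many smooth structures with no Einstein metric.

### Method

LeBrun's estimate comes from curvature inequalities valid for every metric. We use in addition that the self-dual Weyl tensor of an Einstein metric is harmonic. This gives a divergence identity coupling that tensor to the spinor. We also replace the quadratic term in the Seiberg–Witten equations by a nonlinearity adapted to the metric. The proof then reduces to two elementary algebraic lemmas. I do not claim that $13/18$ is optimal.

The divergence identity is related to the integral formulas of Sekigawa [Se] and LeBrun [L4]. The frame calculus is in the style of Derdziński [D]. The modified equations generalize LeBrun's conformal rescaling argument [L3]. The connected sum construction in §5 is Şuvaina's.

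## 2. Local identities

Throughout §§2–4, unless stated otherwise, $g$ is Einstein with scalar curvature $-6$. Let $W$ be its self-dual Weyl tensor, viewed as a trace-free symmetric endomorphism of $\Lambda^+$. Put $w=(\operatorname{tr}W^2)^{1/2}$ and $\Delta=\operatorname{div}\operatorname{grad}$. We use two standard formulas [Be, D]:
$$8\pi^2(2\chi+3\tau)=\int_M(3+4w^2),\qquad \langle W,\Delta W\rangle=-3w^2-18\det W. \tag{2.1}$$

We identify vectors with 1-forms and 4-forms with functions. For 1-forms, $\xi\eta$ means $\langle\xi,\eta\rangle$ and $\xi^2$ means $|\xi|^2$. For a 3-form $\psi$, we write $\psi\simeq Y$ if $\psi=\iota_Y\mathrm{vol}$. In that case $\xi\wedge\psi=\langle\xi,Y\rangle$ and $d\psi=\operatorname{div}Y$.

### Frames

Let $\omega_1,\omega_2,\omega_3$ be a local frame of $\Lambda^+$ with $\omega_i\wedge\omega_j=2\delta_{ij}$. Write $\omega_i=\langle I_i\,\cdot\,,\cdot\rangle$, and orient the frame so that $I_1I_2=I_3$. Then
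$$\xi\wedge\omega_i\simeq-I_i\xi,\qquad \xi\wedge\eta\wedge\omega_i=\langle I_i\xi,\eta\rangle .$$
Let $(i,j,k)$ be a cyclic permutation of $(1,2,3)$. Define 1-forms $a_i$ by $\nabla\omega_i=a_k\otimes\omega_j-a_j\otimes\omega_k$, and put $W_i=W\omega_i=\sum_lW_{il}\omega_l$. The Einstein equation and the Bianchi identity read
$$da_i+a_j\wedge a_k=\tfrac12\omega_i-W_i,\qquad dW_i=a_k\wedge W_j-a_j\wedge W_k. \tag{2.2}$$
Put $v_i=I_ia_i$. Then $d\omega_i\simeq I_i(v_j+v_k)$ and $a_j\wedge a_k\wedge\omega_i=v_jv_k$. Hence
$$\operatorname{div}v_i=-d(a_i\wedge\omega_i)=2W_{ii}-1+v_jv_k-v_i(v_j+v_k).$$
Define
$$t=v_2+v_3,\qquad m=v_2-v_3,\qquad \alpha=-W_{11},\qquad \ell^2=\textstyle\sum_lW_{1l}^2 .$$
Adding the formulas for $i=2,3$ gives
$$\operatorname{div}t=2\alpha-2+\tfrac12(m^2-t^2). \tag{2.3}$$
For any 1-form $\xi$, differentiating $I_1\xi\wedge\omega_1\simeq\xi$ gives
$$d(I_1\xi)\wedge\omega_1=\operatorname{div}\xi+\xi t. \tag{2.4}$$

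The quantities $t,m^2,\alpha,\ell^2$ depend only on $\omega_1$. When computing at a point, we rotate $\omega_2,\omega_3$ so that, at that point,
$$W=\begin{pmatrix}-\alpha&b_2&b_3\\ b_2&\frac\alpha2-\beta&0\\ b_3&0&\frac\alpha2+\beta\end{pmatrix}.$$
With $b=(b_2^2+b_3^2)^{1/2}$, we have
$$w^2=\tfrac32\alpha^2+2b^2+2\beta^2,\qquad \ell^2=\alpha^2+b^2. \tag{2.5}$$
The operators $B=b_3I_2-b_2I_3$ and $B'=b_3I_2+b_2I_3$ are skew and multiply lengths by $b$.

### Harmonic spinors

We use the Clifford convention $\xi\cdot\xi\cdot=-|\xi|^2$. On positive spinors, the operators $\gamma_i=\frac12\omega_i\cdot$ satisfy the quaternion relations, and $\xi\cdot\gamma_i\Psi=-(I_i\xi)\cdot\Psi$.

Let $A$ be a unitary connection on the determinant line bundle of $\mathfrak s$. Put $F=-iF_A$, a closed real form representing $-2\pi c_1(\mathfrak s)$. Let $\Phi$ be a positive spinor with $D_A\Phi=0$.

Where $\Phi\neq0$, choose $\omega_1$ by the condition $\gamma_1\Phi=-i\Phi$, and put
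$$u=|\Phi|^2,\qquad z=u^2,\qquad p=d\log u,\qquad q=2p-t,\qquad f=F\wedge\omega_1 .$$
The form $u\omega_1$ is quadratic in $\Phi$, and so is smooth on all of $M$. After a constant rescaling of $\Phi$, the usual Seiberg–Witten curvature equation is $F^+=\frac32u\omega_1$.

In the unitary frame $(\Phi,\gamma_2\Phi)/|\Phi|$, the $\gamma_i$ are constant matrices. The spin$^c$ connection is therefore $d+\frac12(\sum a_l\gamma_l+i\theta)$, where $\theta$ is a real 1-form with $d\theta=F$. Thus
$$\nabla\Phi=\tfrac12\Big(p+\sum_l a_l\gamma_l+i\theta\Big)\Phi. \tag{2.6}$$
Since $i\xi\cdot\Phi=(I_1\xi)\cdot\Phi$, the Dirac equation says that $p-v_1-t+I_1\theta=0$. Consequently
$$d\big(I_1(t-p)\big)=da_1-F=\tfrac12\omega_1-W_1-a_2\wedge a_3-F. \tag{2.7}$$
Wedging with $\omega_1$ and using (2.4), we get
$$\operatorname{div}(t-p)+(t-p)t=1+2\alpha+\tfrac14(m^2-t^2)-f .$$
Together with (2.3), this gives
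$$\operatorname{div}p=f-3+\tfrac14m^2+\tfrac34t^2-pt. \tag{2.8}$$

Define
$$R=q^2+t^2,\qquad S=2q^2+2qt+3t^2+m^2,$$
$$T=\alpha(10t^2+3qt-2q^2)-6\beta\,mq+2\langle m,B'(3t+q)\rangle+9\langle q,Bt\rangle .$$

**Proposition 6.** Suppose that $D_A\Phi=0$ and $F^+=\frac12f\omega_1$. On $\{\Phi\ne0\}$, put $\xi=\frac32t-p$ and define a vector field $V$ by
$$-(a_2\wedge W_2+a_3\wedge W_3+I_1\xi\wedge W_1)\simeq V .$$
Then
$$\tfrac12\operatorname{div}(zq)=z\big(\tfrac12R+f-2-\alpha\big), \tag{2.9}$$
$$\tfrac12\Delta z=z\big(\tfrac14S+f-3\big), \tag{2.10}$$
$$\operatorname{div}(zV)=z\big(\tfrac14T+2w^2+\ell^2-(1+f)\alpha\big). \tag{2.11}$$

*Proof.* Equations (2.9) and (2.10) follow from (2.3), (2.8) and $dz=2zp$.

The field $V$ is independent of the choice of $\omega_2,\omega_3$, because $(a_2,a_3)$ and $(W_2,W_3)$ rotate in the same way. Substituting $a_2=-\frac12I_2(t+m)$ and $a_3=-\frac12I_3(t-m)$ gives
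$$
\begin{aligned}
V&=(\alpha+B)(2t-p)-\beta m-\tfrac12B'm,\\
dW_1&\simeq I_1\big(\tfrac\alpha2t+\beta m-\tfrac12Bt-\tfrac12B'm\big),\\
\Theta:=a_2\wedge a_3\wedge W_1&=\tfrac\alpha4(m^2-t^2)-\tfrac12\langle m,B't\rangle .
\end{aligned}
$$
Next, differentiate the identities $I_1p\wedge\omega_2=-p\wedge\omega_3$ and $I_1p\wedge\omega_3=p\wedge\omega_2$. Since $dp=0$,
$$
\begin{aligned}
d(I_1p)\wedge\omega_2&=p\wedge d\omega_3+I_1p\wedge d\omega_2=\langle p,I_3m\rangle,\\
d(I_1p)\wedge\omega_3&=-p\wedge d\omega_2+I_1p\wedge d\omega_3=\langle p,I_2m\rangle .
\end{aligned}\tag{2.12}
$$
As $\xi=\frac32(t-p)+\frac12p$, the divergence of $V$ is the sum of the following four terms:
$$
\begin{aligned}
-d(a_2\wedge W_2+a_3\wedge W_3)&=2w^2-2\ell^2-\alpha-2\Theta,\\
-\tfrac32\,d(I_1(t-p))\wedge W_1&=\tfrac32(\alpha+2\ell^2+\Theta-f\alpha),\\
-\tfrac12\,d(I_1p)\wedge W_1&=\tfrac\alpha2\big(f-3+\tfrac14m^2+\tfrac34t^2\big)+\tfrac12\langle m,B'p\rangle,\\
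I_1\xi\wedge dW_1&=\alpha\big(\tfrac34t^2-\tfrac12pt\big)+\beta\,m\xi+\tfrac12\langle p,Bt\rangle+\tfrac12\langle m,B'\xi\rangle .
\end{aligned}
$$
The first line uses (2.2), and the second uses (2.7). The third uses (2.4), (2.8) and (2.12). Adding them gives
$$\operatorname{div}V=2w^2+\ell^2-(1+f)\alpha+\alpha\big(\tfrac54t^2-\tfrac12pt\big)+\beta\,m\xi+\tfrac12\langle p,Bt\rangle+\langle m,B't\rangle .$$
To obtain $z^{-1}\operatorname{div}(zV)$, add
$$2\langle p,V\rangle=\alpha(4pt-2p^2)-2\beta\,mp+4\langle p,Bt\rangle+\langle m,B'p\rangle .$$
Substituting $p=(q+t)/2$ yields (2.11). ∎

## 3. Two algebraic lemmas

Define the following functions of a trace-free symmetric $3\times3$ matrix $W$:
$$
E=\begin{cases}\frac12w^2,&w\le\frac94,\\[2pt] \frac94w-\frac{81}{32},&w\ge\frac94,\end{cases}
\qquad
G=\min\Big(1,\frac9{4w}\Big)\Big(\tfrac32w^2+9\det W\Big),
$$
with $G(0)=0$. The function $E$ is convex and $C^1$, and $E\le\frac12w^2$. The function $G$ is continuous.

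The first lemma controls the gradient terms in Proposition 6.

**Lemma 7.** For all $W,q,t,m$, we have $\frac34T\le\frac{36}5R+ES$.

*Proof.* If $R=0$, then $T=0$ and the claim is clear. Otherwise, scale $(q,t,m)$ so that $R=1$, and put
$$X=t^2-q^2,\qquad Y=2qt,\qquad Z=2|q\wedge t| .$$
Then $X^2+Y^2+Z^2=1$. Moreover,
$$H:=10t^2+3qt-2q^2=4+6X+\tfrac32Y,$$
$$S=S_0+m^2,\qquad S_0=\tfrac52+\tfrac12X+Y\ge\tfrac{5-\sqrt5}2>\tfrac43 .$$

The part of $T$ involving $m$ is $\langle m,(-6\beta+2B')q+6B't\rangle$. Since $B'$ is skew, this is at most $|m|\sqrt{36\beta^2+40b^2}$. Also $\langle q,Bt\rangle\le\frac12bZ$. By (2.5) and the Cauchy–Schwarz inequality,
$$T\le wU,\qquad\text{where}\quad U=\Big(\tfrac23H^2+\tfrac12\big(\sqrt{40}\,|m|+\tfrac92Z\big)^2\Big)^{1/2} .$$
Apply $\frac92\sqrt{40}\,|m|Z\le\delta m^2+\frac{405}{2\delta}Z^2$ with $\delta=\frac{28}5$ and with $\delta=10$. This gives
$$U^2\le\tfrac23H^2+\tfrac{128}5m^2+47Z^2,\qquad U^2\le\tfrac23H^2+30m^2+31Z^2. \tag{3.1}$$

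Using $Z^2=1-X^2-Y^2$, we have the identities
$$
\begin{aligned}
\tfrac{128}5S_0-\tfrac23H^2-47Z^2&=6\big(X-Y-\tfrac12\big)^2+\big(17X^2-\tfrac{66}5X\big)+\big(\tfrac{79}2Y^2+\tfrac{58}5Y\big)+\tfrac{29}6,\\
9S_0^2-1-\tfrac23H^2-31Z^2&=\tfrac32(X-Y-1)^2+\big(\tfrac{31}4X^2-\tfrac{13}2X\big)+\big(37Y^2+34Y\big)+\tfrac{145}{12}.
\end{aligned}
$$
Minimizing each bracket separately, the first expression is at least $-2.6-0.9+\frac{29}6>0$. The second is at least $-1.4-7.9+\frac{145}{12}>0$. Since $S_0>\frac43$, we also have
$$9S^2-(9S_0^2-1+30m^2)\ge(3m^2-1)^2\ge0 .$$
Hence (3.1) implies
$$U^2\le\tfrac{128}5S,\qquad U\le3S .$$

For $w\le\frac94$, the first bound gives
$$\tfrac34wU\le w\sqrt{\tfrac{72}5S}\le\tfrac{36}5+\tfrac12w^2S .$$
For $w\ge\frac94$, take this inequality at $w=\frac94$ and add $\frac34(w-\frac94)U\le\frac94(w-\frac94)S$. ∎

The second lemma controls the remaining terms. Regard $f$ as a real variable, and put
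$$\Lambda(f)=\tfrac{18}5(f-2-\alpha)-\tfrac34\big(2w^2+\ell^2-(1+f)\alpha\big)-(3-f)E,$$
$$L_0(f)=3+4w^2-\tfrac{13}{18}f^2-G,\qquad L_1(f)=3+4w^2-\tfrac{13}{18}f^2+\Lambda(f).$$
Both $L_0$ and $L_1$ are concave in $f$. Only $L_1$ depends on the choice of $\omega_1$.

**Lemma 8.** For every $W$, there is $f_W\in[0,3]$ such that $L_0(f_W)>0$ and $L_1(f_W)>0$ for every choice of $\omega_1$. Moreover, $L_0(0)>0$ and $L_1(3)>0$ always hold.

*Proof.* Let $-\mu$ be the least eigenvalue of $W$, and put $r=\sqrt{2/3}\,w$. Then
$$|\alpha|\le r,\qquad \alpha\le\mu,\qquad 0\le\mu\le r,$$
$$\det W=\tfrac12\mu w^2-\mu^3,\qquad 9\det W\le\sqrt{3/2}\,w^3\le1.225\,w^3 .$$
Let $0\le f\le3$. Since $E\le\frac12w^2$ and $\ell^2\le\frac14\alpha^2+\frac12w^2$,
$$L_1(f)\ge3-\tfrac{13}{18}f^2+\tfrac{18}5(f-2)+\big(\tfrac58+\tfrac f2\big)w^2-\Big[\tfrac3{16}\alpha^2+\big(\tfrac{57}{20}-\tfrac34f\big)\alpha\Big].$$
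It follows that $L_1(f)\ge P(f,r)$, where
$$P(f,r)=3-\tfrac{13}{18}f^2+\tfrac{18}5(f-2)-\big(\tfrac{57}{20}-\tfrac34f\big)r+\tfrac34(1+f)r^2 .$$
The square bracket is increasing in $\alpha$ for $\alpha\ge-1$. So when $r\le1$, we also have $L_1(f)\ge P(f,\mu)$.

First, $P(3,r)=\frac1{10}-\frac35r+3r^2>0$, so $L_1(3)>0$. We now choose $f_W$ in three cases.

*Case 1: $w\le\frac23$.* Take $f_W=2+\frac7{16}\mu$. Here $\mu\le r<\frac59$, and so
$$4w^2-G=\big(\tfrac52-\tfrac92\mu\big)w^2+9\mu^3\ge\tfrac{15}4\mu^2+\tfrac94\mu^3 .$$
Dropping nonnegative cubic terms, we obtain
$$
\begin{aligned}
L_0(f_W)&\ge\tfrac19-\tfrac{91}{72}\mu+\big(\tfrac{15}4-\tfrac{637}{4608}\big)\mu^2\ \ge\ \tfrac19-1.264\,\mu+3.611\,\mu^2,\\
P(f_W,\mu)&\ge\tfrac19-\tfrac{187}{180}\mu+\big(\tfrac{165}{64}-\tfrac{637}{4608}\big)\mu^2\ \ge\ \tfrac19-1.039\,\mu+2.439\,\mu^2 .
\end{aligned}
$$
Both quadratics have negative discriminant, since
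$$1.264^2<1.6<\tfrac49(3.611),\qquad 1.039^2<1.08<\tfrac49(2.439).$$

*Case 2: $\frac23\le w\le2$.* Take $f_W=2$. Then
$$L_0(2)\ge\tfrac19+w^2(2.5-1.225\,w)>0 .$$
Here $r>0.54$. The function $P(2,r)=\frac19-\frac{27}{20}r+\frac94r^2$ is positive at $r=0.54$ and increasing beyond it.

*Case 3: $w\ge2$.* Take $f_W=\frac32$. We have
$$4w^2-G\ge\begin{cases}w^2(2.5-1.225\,w),&2\le w\le\frac94,\\ w(1.24375\,w-3.375),&w\ge\frac94 .\end{cases}$$
Each expression is smallest on its interval at $w=\frac94$, where it exceeds $-1.3$. Hence $L_0(\frac32)>\frac{11}8-1.3>0$. Also $r>\frac32$, so
$$P(\tfrac32,r)=-\tfrac{17}{40}-\tfrac{69}{40}r+\tfrac{15}8r^2>0 .$$

Finally, $L_0(0)\ge L_0(f_W)>0$. ∎

## 4. Proof of Theorem 1

If the scalar curvature is nonnegative, every solution of the usual Seiberg–Witten equations has $\Phi=0$. A solution exists, so $c_1(\mathfrak s)^+=0$, and the claim is the Hitchin–Thorpe inequality. We may therefore assume that the scalar curvature is $-6$. We prove the strict inequality in this case.

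### Step 1: choosing the nonlinearity

For $(x,u)\in M\times[0,1]$, call $f\in[0,3]$ *admissible* if
$$(1-u^2)L_0(f)+u^2L_1(f)>0$$
at $x$, for every choice of $\omega_1$.

By concavity and Lemma 8, the admissible values form a nonempty interval. The choices of $\omega_1$ form a compact sphere, so a value admissible at one point is admissible nearby. By Lemma 8 and compactness of $M$, the value $0$ is admissible for $u$ near $0$, and $3$ is admissible for $u$ near $1$.

A partition of unity now gives a smooth, everywhere admissible function $\phi(x,u)$ on $M\times[0,1]$, equal to $0$ near $u=0$ and to $3$ near $u=1$. Extend it smoothly to $M\times[0,\infty)$ so that
$$\phi>3\ \text{ for }u>1,\qquad \phi=3u\ \text{ for }u\ge2 .$$

### Step 2: solving the modified equations

We claim that there is a smooth solution of
$$D_A\Phi=0,\qquad F^+=\tfrac12\,\phi(x,|\Phi|^2)\,\omega_1. \tag{4.1}$$
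The right side is $\frac12(\phi/u)\cdot u\omega_1$. It is a smooth, gauge-invariant function of $\Phi$ that vanishes at $\Phi=0$.

For $\lambda\in[0,1]$, put $\phi_\lambda=3(1-\lambda)u+\lambda\phi$. For a self-dual form $\eta$, consider
$$D_A\Phi=0,\qquad F^+=\tfrac12\phi_\lambda\,\omega_1+\eta. \tag{4.2}$$
At $\lambda=0$, these are the usual perturbed Seiberg–Witten equations.

Formula (2.8) used only the Dirac equation. At a positive maximum of $u$, we have $p=0$ and $\operatorname{div}p\le0$. So at that point (2.8) gives
$$\phi_\lambda+\eta\wedge\omega_1=f\le3. \tag{4.3}$$
Hence $u\le\max(2,\,1+\|\eta\|_\infty)$ on $M$, and $F^+$ is bounded in $L^\infty$ uniformly in $\lambda$.

Put $A$ in Coulomb gauge relative to a fixed connection, with bounded harmonic part. Elliptic estimates then bound $A$ in $W^{1,n}$ for every finite $n$. The Dirac equation bounds $\Phi$ in $W^{2,n}$, and iteration bounds all derivatives. Thus the solutions of (4.2) are compact modulo gauge as $(\lambda,\eta)$ ranges over a compact set.

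The rest of the usual proof of invariance [Mo, Chapter 6] does not depend on the form of the nonlinear term:

* Reducible solutions satisfy $F^+=\eta$. A generic path of perturbations avoids them because $b^+\ge2$.
* At an irreducible solution, variations of $\eta$ span the target of the curvature equation. Variations of $(A,\Phi)$ span the target of the Dirac equation, by unique continuation. This gives transversality for generic paths.
* The linearization changes only by terms of order zero, so the index and the orientation are unaffected.

So for generic $\eta$, the moduli space at $\lambda=1$ is cobordant to a usual Seiberg–Witten moduli space, inside the space of irreducible configurations modulo gauge. It is nonempty because the invariant of $\mathfrak s$ is nonzero. Letting $\eta\to0$ and using compactness gives a solution of (4.1).

For this solution, (4.3) gives $\phi\le3$ at a positive maximum of $u$. Therefore
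$$0\le z=u^2\le1\quad\text{on }M .$$
The function $f=\phi(x,u(x))$ is smooth on $M$, and $|F^+|^2=\frac12f^2$. Orthogonal projection onto harmonic forms gives
$$\int_Mf^2\ \ge\ 8\pi^2(c_1(\mathfrak s)^+)^2. \tag{4.4}$$

### Step 3: integration

The spinors $\Phi,i\Phi,\gamma_2\Phi,\gamma_3\Phi$ are orthogonal over $\mathbb R$. So (2.6) shows that $p,a_2,a_3$ are $O(u^{-1/2})$, and the same then holds for $q,t,m,V$. The right sides of (2.9)–(2.11) are therefore $O(u)$. We extend all terms with a factor $z$ by zero across $\{\Phi=0\}$. Equation (2.10) then holds everywhere, since $z=|\Phi|^4$.

The right sides of (2.9) and (2.11) have integral zero. To see this, multiply $zq$ and $zV$ by $h(u/\delta)$, where $h$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Since $|du|=O(u^{1/2})$, the extra term in each divergence is $O(\delta)$. Now apply the divergence theorem and let $\delta\to0$. We obtain
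$$\int z\big(\tfrac12R+f-2-\alpha\big)=0, \tag{4.5}$$
$$\int z\big(\tfrac14T+2w^2+\ell^2-(1+f)\alpha\big)=0. \tag{4.6}$$

Since $E$ is convex in $W$, formula (2.1) gives the distributional inequality
$$\Delta E\ \ge\ \min\Big(1,\frac9{4w}\Big)\langle W,\Delta W\rangle=-2G .$$
Indeed, for a smooth convex radial function $\widehat E$, the chain rule gives $\Delta\widehat E(W)\ge D\widehat E(W)(\Delta W)$. Radial mollification approximates $E$ by such functions in $C^1_{\rm loc}$.

Testing against the smooth function $1-z\ge0$ and using (2.10), we find
$$\int zE\big(\tfrac14S+f-3\big)=-\tfrac12\int E\,\Delta(1-z)\le\int(1-z)G. \tag{4.7}$$

Add $\frac{18}5$ times (4.5) and $-\frac34$ times (4.6) to (4.7). The result is
$$\tfrac14\int z\Big(\tfrac{36}5R+ES-\tfrac34T\Big)+\int\big(z\Lambda(f)-(1-z)G\big)\le0 .$$
By Lemma 7, the first integral is nonnegative, so the second is nonpositive. Therefore
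$$\int\Big(3+4w^2-\tfrac{13}{18}f^2\Big)\ \ge\ \int\big((1-z)L_0(f)+zL_1(f)\big)\ >\ 0,$$
where the last inequality holds because $\phi$ is admissible. Combining this with (2.1) and (4.4) proves Theorem 1. ∎

## 5. Applications

### Proof of Corollary 2

Let $M=X\#\Sigma\#k\overline{\mathbb{CP}}{}^2$, with exceptional classes $e_1,\dots,e_k$. We use the standard gluing formula [KMT, FS]. Suppose a spin$^c$ structure on $M$ restricts to $\mathfrak s_X$ on $X$ and has real Chern class $c_1(\mathfrak s_X)+\sum\pm e_i$. Then its Seiberg–Witten invariant equals that of $\mathfrak s_X$, up to sign.

Let $a$ be a basic class of $X$. Its moduli space has nonnegative expected dimension, so $a^2\ge c_1^2(X)$. Suppose $M$ has an Einstein metric. Following LeBrun, choose the signs so that $\pm e_i\cdot a^+\ge0$ for each $i$. Then
$$\Big(\big(a+\textstyle\sum\pm e_i\big)^+\Big)^2\ge(a^+)^2\ge a^2\ge c_1^2(X)>0 .$$
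Theorem 1 gives $c_1^2(X)-k>\frac{13}{18}c_1^2(X)$, that is, $k<\frac5{18}c_1^2(X)$. ∎

### The non-Einstein manifolds

Call a manifold *completely decomposable* if it is diffeomorphic to a connected sum of copies of $\mathbb{CP}^2$ and $\overline{\mathbb{CP}}{}^2$. Call $X$ *almost completely decomposable* (ACD) if $X\#\mathbb{CP}^2$ is completely decomposable. We use the following result.

**Theorem (Braungardt–Kotschick [BK, Theorem 4 and its proof]).** For every $\varepsilon'>0$ there is $C'$ with the following property. Every pair of positive integers $(x,y')$ with $y'\le(9-\varepsilon')x-C'$ is the pair $(\chi_h,c_1^2)$ of infinitely many simply connected ACD symplectic manifolds $X_j$. These are distinguished by their Seiberg–Witten invariants: for $j\ne j'$, no isometry $H^2(X_j;\mathbb Z)\to H^2(X_{j'};\mathbb Z)$ preserves $|SW|$.

The last assertion comes from their construction by logarithmic transformations; see also the proof of [BK, Proposition 2].

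**Proposition 9.** For each $\varepsilon\in(0,1)$ there is $C$ with the following property. Let $x,y$ be positive integers with $y\le(\frac{13}2-\varepsilon)x-C$, and let $\Gamma$ be a finite group acting freely on $S^3$. Then there are infinitely many pairwise non-diffeomorphic manifolds with fundamental group $\Gamma$ and $(\chi_h,c_1^2)=(x,y)$, each having a $\overline{\mathbb{CP}}{}^2$ summand and no Einstein metric. If $d=|\Gamma|\ge2$, their universal covers are diffeomorphic to $N(dx,dy)$.

*Proof.* Put $y'=\lceil\frac{18}{13}y\rceil$ and $k=y'-y$. Then $k\ge\frac5{18}y'>0$. Take $\varepsilon'=\frac{18}{13}\varepsilon$. If $C$ is large enough, then $x\ge2$ and $y'\le(9-\varepsilon')x-C'$. Let $X_j$ be the resulting Braungardt–Kotschick manifolds. They have $b^+=2x-1\ge3$, and they have nonzero Seiberg–Witten invariants by Taubes' theorem [T].

Let
$$\Sigma=\partial\big((S^3/\Gamma\setminus\mathring B^3)\times D^2\big).$$
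This is a rational homology sphere with fundamental group $\Gamma$. Its universal cover is the boundary of the product of $D^2$ with a three-sphere minus $d$ open balls, which is $\#(d-1)(S^2\times S^2)$. Set
$$M_j=X_j\#\Sigma\#k\overline{\mathbb{CP}}{}^2 .$$
These manifolds have the required invariants. By Corollary 2, they have no Einstein metric.

Suppose infinitely many $M_j$ were diffeomorphic to one manifold $M$ in the family. The diffeomorphisms preserve orientation, since $\tau=y-8x\ne0$. Each gives an orthogonal splitting
$$H^2(M;\mathbb Z)/\text{torsion}\cong H^2(X_j;\mathbb Z)\oplus\langle e_1,\dots,e_k\rangle .$$
Each $2e_i$ is a difference of two basic classes of $M$, and $M$ has finitely many basic classes. So two indices $j\neq j'$ give the same classes $e_1,\dots,e_k$. By the gluing formula, the resulting isometry $H^2(X_j;\mathbb Z)\cong H^2(X_{j'};\mathbb Z)$ preserves $|SW|$, a contradiction. We may therefore pass to a pairwise non-diffeomorphic subsequence.

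Finally, let $d\ge2$. Since $k\geq1$ and $(S^2\times S^2)\#\overline{\mathbb{CP}}{}^2\cong\mathbb{CP}^2\#2\overline{\mathbb{CP}}{}^2$,
$$\widetilde M_j\cong dX_j\ \#\ (d-1)\mathbb{CP}^2\ \#\ (dk+d-1)\overline{\mathbb{CP}}{}^2 .$$
The ACD property lets us decompose the copies of $X_j$ one at a time, because a $\mathbb{CP}^2$ summand remains after each step. Comparing characteristic numbers gives $\widetilde M_j\cong N(dx,dy)$. ∎

### Proof of Theorem 4

Apply Proposition 9 to $(x/d,y/d)$. The deck transformations give free $\Gamma$-actions on $N(x,y)$. They are inequivalent because their quotients are not diffeomorphic. An invariant Einstein metric would descend to the quotient, which is impossible.

Since $\chi=12x-y$ and $\tau=y-8x<0$, the condition $y\ge6x$ is equivalent to $\chi\ge3|\tau|$. In that case, the Li–Sun theorem gives an Einstein metric on $N(x,y)$. ∎

### Proof of Theorem 3

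We construct the $Z_i$ by the Godeaux–Serre method. Let a generator of $\mathbb Z/d$ act on $\mathbb{CP}^6$ by multiplying the last three coordinates by $e^{2\pi i/d}$. Every nontrivial element has fixed set $\mathbb{CP}^3\sqcup\mathbb{CP}^2$.

Let $n_1,\dots,n_4$ be positive multiples of $2d$. The invariant polynomials of degree $n_l$ have no common zero, because they include the $n_l$-th powers of the coordinates. By Bertini's theorem, four general invariant hypersurfaces of these degrees meet transversally in a smooth surface $\widetilde Z$ that misses the fixed set.

By the Lefschetz theorem, $\widetilde Z$ is simply connected and has an integral homology class of degree one. Its canonical bundle $\mathcal O(\sum n_l-7)$ is ample and has odd degree on this class. So $\widetilde Z$ is not spin. As a complete intersection, it is ACD [MM].

The quotient $Z=\widetilde Z/(\mathbb Z/d)$ has fundamental group $\mathbb Z/d$ and ample canonical bundle. It has a Kähler–Einstein metric by the Aubin–Yau theorem [Be, Chapter 11]. Its intersection form is odd, since $w_2(Z)$ is nonzero on the image of the degree-one class.

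With $D=n_1n_2n_3n_4$, adjunction gives
$$c_1^2(\widetilde Z)=D\Big(\sum n_l-7\Big)^2,\qquad \tau(\widetilde Z)=-\tfrac13D\Big(\sum n_l^2-7\Big).$$
Since $8\chi_h=c_1^2-\tau$, the slope of $Z$ is
$$\frac{24}{3+\rho},\qquad\text{where}\quad\rho=\frac{\sum n_l^2-7}{(\sum n_l-7)^2}.$$

Let $Z_i$ be the surface with $n_1=2di$ and $n_2=n_3=n_4=2d\lceil\nu i\rceil$, where $0<\nu<1$. As $i\to\infty$, we have $\rho\to(1+3\nu^2)/(1+3\nu)^2$. This limit takes every value in $(\frac14,1)$, so we can choose $\nu$ to make the slopes tend to $\sigma$. Also $\chi_h(Z_i)$ and $\chi(Z_i)$ tend to infinity.

Fix $0<\varepsilon<\frac{13}2-\sigma$. After discarding finitely many $i$, the invariants $(x_i,y_i)=(\chi_h,c_1^2)(Z_i)$ satisfy
$$6x_i<y_i\le\big(\tfrac{13}2-\varepsilon\big)x_i-C .$$
Let $M_{i,j}$ be the manifolds given by Proposition 9 for $(x_i,y_i)$ and $\Gamma=\mathbb Z/d$. Properties (2) and (3) follow at once.

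Hambleton and Kreck [HK, Theorem C] proved that smooth four-manifolds with finite cyclic fundamental group are classified up to homeomorphism by the fundamental group, the intersection form modulo torsion, and the $w_2$-type. The manifolds $Z_i$ and $M_{i,j}$ have odd indefinite forms of equal rank and signature. They have the same $w_2$-type, since their universal covers are not spin. They are therefore homeomorphic. Proposition 9 and property (2) show that they are pairwise non-diffeomorphic. This proves (1).

The surface $\widetilde Z_i$ has a nonzero Seiberg–Witten invariant, while all the invariants of $N(dx_i,dy_i)$ vanish. Since $\widetilde Z_i$ is ACD and has the same characteristic numbers, (4) follows.

Finally, $6x_i<y_i<8x_i$ implies that $\widetilde M_{i,j}\cong N(dx_i,dy_i)$ satisfies $\chi>3|\tau|$. The Li–Sun theorem gives (5). ∎

### Proof of Corollary 5

By [BK, Corollary 1], there are $n$-tuples of homeomorphic, pairwise non-diffeomorphic, simply connected non-spin surfaces with ample canonical bundle, whose slopes are dense in $[4,8]$. These surfaces have negative Kähler–Einstein metrics.

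Choose tuples realizing infinitely many distinct slopes in $[6.1,6.4]$. Their values of $\chi_h$ tend to infinity, so Proposition 9, with $\Gamma$ trivial, applies to all but finitely many of their pairs $(x,y)$. It gives infinitely many non-Einstein manifolds for each such pair. By Freedman's theorem [Fr], these manifolds, the surfaces in the tuple, and $N(x,y)$ are all homeomorphic. The last has a positive Einstein metric by the Li–Sun theorem. ∎
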